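\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\numberwithin{equation}{section}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem*{thmr}{Theorem 1 (rough version)}
\newtheorem*{thmf}{Theorem 1 (final version)}
\newtheorem*{conj}{AdS instability conjecture}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newcommand{\tm}{\tilde m}
\newcommand{\bk}{\bar\kappa}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\pu}{\partial_u}
\newcommand{\pv}{\partial_v}

\begin{document}
\title{A short proof of the instability of AdS\\ for the Einstein--massless Vlasov system}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Dafermos and Holzegel conjectured that, under reflecting boundary conditions, arbitrarily small perturbations of Anti-de~Sitter spacetime can collapse to black holes. Moschidis proved this for the spherically symmetric Einstein--massless Vlasov system, with smallness measured in a scale invariant norm.

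We give a short proof of his theorem, for the same class of data and the same norm. The data consist of rescaled copies of one beam, followed by a single beam of larger amplitude. Their blueshift is governed by the iterates of the map $\sigma\mapsto-\log(1-\sigma)$, and one continuity argument for the Kodama energy of the particles justifies this reduction. A monotonicity formula then produces the trapped sphere. Data of size $O(1/n)$ collapse after fewer than $n$ reflections.
\end{abstract}

\section{Introduction}

Anti-de~Sitter spacetime is the simplest solution of the Einstein equations with cosmological constant $\Lambda<0$. We choose the unit of length so that $\Lambda=-3$. In $3+1$ dimensions its metric is then
\[
g_{AdS}=-(1+r^2)\,dt^2+(1+r^2)^{-1}dr^2+r^2g_{\mathbb S^2}.
\]
The conformal boundary $\cI=\{r=\infty\}$ is timelike, so the evolution problem requires a boundary condition. A reflecting condition prevents perturbations from dispersing, and in 2006 Dafermos and Holzegel \cite{DH} proposed the following.

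\begin{conj}
With reflecting conditions on $\cI$, black holes can form from arbitrarily small perturbations of the AdS initial data.
\end{conj}

The first numerical evidence came from Bizo\'n and Rostworowski \cite{BR}, who studied a spherically symmetric scalar field and attributed the collapse to resonances between modes. Dimitrakopoulos, Freivogel, Lippert and Yang \cite{DFLY} analysed the focusing of thin shells in position space. The rigorous results are due to Moschidis. He treated null dust outside an inner mirror in \cite{Mdust}, and the Einstein--massless Vlasov system with a regular centre in \cite{M}, using the well-posedness theory of \cite{MWP}. For the vacuum equations the conjecture remains open; see \cite{KM} for a recent discussion. The proof in \cite{M} takes about two hundred journal pages, and the purpose of this paper is to give a short one.

\subsection{The main result: AdS instability for the Einstein--massless Vlasov system}

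The unknowns are a metric $g$ and a density $f\ge0$ on the future null vectors, which is constant along the geodesic flow and satisfies
\begin{equation}\label{EV}
Ric-\tfrac12Rg+\Lambda g=8\pi T[f].
\end{equation}

\begin{thmr}
There are smooth, spherically symmetric, asymptotically AdS data for \eqref{EV}, arbitrarily small in the scale invariant norm of \cite{M}, whose development under the reflecting boundary condition contains a trapped sphere.
\end{thmr}

The precise statement is in Section \ref{sec:main}. We use no result of \cite{M}. From \cite{MWP} we take only the solution of the constraint equations, the existence of the maximal development and two continuation criteria. These are stated in Section \ref{sec:ivp}, and they are also inputs to \cite{M}.

\subsection{Sketch of the proof and further discussion}

\subsubsection{First stage of the instability: Growth of the blueshift}

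We send in $N+1$ thin beams. Beam $i$ runs ahead of a fixed radial light ray by a time $d_i$, and the $d_i$ decrease geometrically. For $i<N$ its mass is $x_*d_i/8N$, where $x_*$ is small. On each passage through the centre, beam $i$ is still ingoing when it crosses the beams $j<i$, which have already bounced.

Heuristically, crossing an outgoing shell of mass $M$ at radius $r$ multiplies the energy of a particle by $e^{2M/r}$. If beam $j$ has been blueshifted by a factor $e^\beta$, its mass has grown by $e^\beta$, and it is met at radius $\frac12d_je^{-\beta}$. Put $x=x_*i/N$ and let $N\to\infty$. The logarithmic blueshift after $k$ passages should then satisfy
\begin{equation}\label{model}
\beta_k(x)-\beta_{k-1}(x)=\frac12\int_0^xe^{2\beta_k(x')}\,dx',\qquad \beta_0=0 .
\end{equation}
This system can be solved exactly. With $\sigma_k=\int_0^xe^{2\beta_k}$ it becomes $\sigma_k'=\sigma_{k-1}'e^{\sigma_k}$, that is,
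\[
\sigma_k=-\log(1-\sigma_{k-1}),\qquad \sigma_0=x .
\]
We can therefore choose $x_*\le2/n$ so that $\sigma_k(x_*)<1$ for $k<n$, while $\sigma_n(x_*)=S$ is as large as we please.

\subsubsection{Second stage of the instability: Trapped surface formation}

The ratio of mass to width of the last beam is a small number $a$, depending only on $n$. This beam passes harmlessly through the centre $n-1$ times. On its $n$-th approach its energy is multiplied by $e^{S/2}$. If $e^{S/2}$ is much larger than $1/a$, its Schwarzschild radius exceeds both its width and its impact parameter, and it collapses.

\subsubsection{Discussion: Comparison with earlier work}

The physical mechanism is that of \cite{Mdust,M}. In particular, the use of many beams at separated scales, a discrete form of \eqref{model}, and the special role of the last beam all come from \cite{M}. The energy exchange between crossing null shells goes back to Dray and 't~Hooft \cite{DtH} and to Redmount \cite{Red}. The proof becomes short for three reasons.
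\begin{enumerate}
\item In \cite{M} the scales form towers of exponentials, and the amplitudes are tuned by solving a recursion backwards from a prescribed profile. Here the scales are geometric, all amplitudes but one are equal, and \eqref{model} is solved explicitly.
\item In \cite{M} the masses and separations of the beams are followed through each intersection, and the errors require higher order estimates for the metric. We follow one quantity, the Kodama energy \cite{Kod} of a single geodesic. Its equation involves no derivative of the metric. For radial geodesics it also determines the separation of the beams.
\item The collapse is deduced from monotonicity and a barrier, which need no smallness of $2m/r$. The monotonicity is the massless version of a computation of Andr\'easson and Rein \cite[Lemma 4.2]{AR}. For the confinement of an ingoing Vlasov shell, see also \cite{AKR}.
\end{enumerate}
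The proof also shows that data of size $O(\varepsilon)$ can collapse within $O(\varepsilon^{-1})$ reflections. The construction in \cite{M} uses about $\varepsilon^{-3/2}$.

\subsection{Outline of the paper}

Sections \ref{sec:eq}--\ref{sec:main} contain the equations, the quoted results and the statement of the theorem. Section \ref{sec:id} derives the identities for the geodesic flow, and Section \ref{sec:data} constructs the data. The two stages of the instability occupy Sections \ref{sec:first} and \ref{sec:final}.

\section{The Einstein--massless Vlasov system in spherical symmetry}\label{sec:eq}

\subsection{The metric}

We write $g=-\Omega^2du\,dv+r^2g_{\mathbb S^2}$ on a subdomain of $\{u\ge0,\ u<v<u+\pi\}$. The axis is $\{v=u\}$. Conformal infinity is $\cI=\{v=u+\pi\}$, where $1/r$ and $\Omega^2/r^2$ extend smoothly. For AdS, $r=\tan\frac{v-u}2$ and $\Omega^2=1+r^2$. The Hawking mass $m$ and the renormalised mass $\tm$ are defined by
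\[
A:=-4\Omega^{-2}\pu r\,\pv r=1-\frac{2m}r=1+r^2-\frac{2\tm}r .
\]
A sphere is \emph{trapped} if $2m/r>1$, that is, if $A<0$. We use the following consequences of \eqref{EV}:
\begin{gather}
\pu\pv(r^2)=-\tfrac12(1+3r^2)\Omega^2+8\pi r^2T_{uv},\label{wave}\\
\pu(\Omega^{-2}\pu r)=-4\pi r\Omega^{-2}T_{uu},\qquad \pv(\Omega^{-2}\pv r)=-4\pi r\Omega^{-2}T_{vv},\label{ray}\\
\pv\tm=8\pi r^2\Omega^{-2}(\pv r\,T_{uv}-\pu r\,T_{vv}).\label{dm}
\end{gather}
We have $\pu r<0$ on $\{u=0\}$ and near $\cI$, and hence everywhere by \eqref{ray}. Set
\[
\kappa=\frac{\Omega^2}{-4\pu r},\qquad \bk=\frac{\Omega^2}{4\pv r},\qquad\text{so that}\qquad \pv r=\kappa A,\quad -\pu r=\bk A .
\]
We use $\bk$ only where $A>0$. Since $\pu+\pv$ is tangent to the axis and to $\cI$, we have $\kappa=\bk$ on both. By \eqref{ray},
\begin{equation}\label{kmono}
\pu\kappa\le0,\quad\text{with equality in vacuum.}
\end{equation}

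\subsection{The Vlasov field}

Let a dot denote the derivative in an affine parameter $s$. A null geodesic with momentum $(p^u,p^v)=(\dot u,\dot v)$ and conserved angular momentum $l$ satisfies
\begin{equation}\label{geo}
\Omega^2p^up^v=\frac{l^2}{r^2},\qquad (\Omega^2p^u)^{\cdot}=\frac{l^2}{r^2}\,\pv\log\frac{\Omega^2}{r^2},\qquad (\Omega^2p^v)^{\cdot}=\frac{l^2}{r^2}\,\pu\log\frac{\Omega^2}{r^2}.
\end{equation}
Reflection at $\cI$ preserves $l$ and interchanges the limits of $\Omega^2p^u$ and $\Omega^2p^v$. We write $f=\bar f\,\delta(\Omega^2p^up^v-l^2/r^2)$. The Vlasov equation and the boundary condition say that $\bar f$ is constant along reflected geodesics.

A \emph{particle} is a reflected geodesic in the support of $f$. All our particles have $l>0$, so $u$ and $v$ increase strictly along them. On the null momenta $q$ at a given point, define $d\nu=16\pi^2\bar f\,\frac{dq^u}{q^u}\,l\,dl$. Then
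\begin{equation}\label{T}
8\pi r^2T_{ab}=\int q_aq_b\,d\nu\quad(a,b\in\{u,v\}),\qquad q_u=-\tfrac12\Omega^2q^v,\quad q_v=-\tfrac12\Omega^2q^u .
\end{equation}
By Liouville's theorem there is a flow invariant measure $\cN$ on the set of particles, the particle number. On the cones $u=\text{const}$ and $v=\text{const}$ it is given respectively by
\begin{equation}\label{dN}
d\cN=\tfrac14\Omega^2q^u\,d\nu\,dv,\qquad d\cN=\tfrac14\Omega^2q^v\,d\nu\,du .
\end{equation}

\section{The characteristic initial-boundary value problem}\label{sec:ivp}

Initial data are triples $(r,\Omega^2,\bar f(v;p^u,l))$ on $\{u=0,\ 0\le v<\pi\}$ that solve the second equation in \eqref{ray}. As in \cite{M,MWP}, $\mathfrak B_0$ denotes the class of asymptotically AdS data which are smoothly compatible at the axis and at $\cI$, and for which $\Omega^2(p^u+p^v)$ is bounded on the support of $f$. We need the compatibility conditions only through the following statement.

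\begin{prop}[{\cite[Lemmas 3.1 and 3.3]{MWP}}]\label{P:data}
Let $F(v,z,l)\ge0$ be smooth, with compact support in $(0,\pi)\times(0,\infty)^2$. There is a unique asymptotically AdS data set with
\begin{equation}\label{gauge}
\bk=\frac{\pv r}{1+r^2},\qquad \bar f(v;p^u,l)=F(v,\pv r\,p^u,l).
\end{equation}
If $\mathcal M[F]=\frac\pi2\iiint (r_{AdS}\,\pv r_{AdS})^{-1}zF\,l\,dz\,dl\,dv$ is smaller than an absolute constant, then $|\bk-\frac12|\le C\mathcal M[F]$. For any $\eta\in(0,1)$, the data can be brought into $\mathfrak B_0$ by a change of the coordinate $v\in[0,\pi]$ whose derivative is within $\eta$ of $1$, and which is the identity from $v=0$ to beyond the support of $F$.
\end{prop}

\begin{prop}[{\cite[Theorem 4.1 and Corollary 4.2]{MWP}}]\label{P:max}
Every data set in $\mathfrak B_0$ has a unique maximal smooth future development with the reflecting boundary condition. Its domain has achronal future boundary and contains a strip $\{0\le u<u_1,\ u<v<u+\pi\}$ with $u_1>0$.
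\end{prop}

\begin{prop}[{\cite[Corollary 5.1 and Proposition 5.1]{MWP}; compare \cite{DR}}]\label{P:ext}
\
\begin{enumerate}
\item[(i)] There is an absolute constant $\delta\in(0,\frac1{10})$ with the following property. If the maximal development contains the strip $\{0\le u<u_1\}$ and $2\tm/r\le\delta$ there, then it contains a strictly larger strip.
\item[(ii)] Let a smooth solution be given on a neighbourhood of $[u_1,u_2]\times[v_1,v_2]\setminus\{(u_2,v_2)\}$, with $r$, $1/r$ and $\tm$ bounded above. Suppose that, on the two past edges, $\pu r<0$ and $\Omega^2(p^u+p^v)$ is bounded on the support of $f$. Then the solution extends smoothly to a neighbourhood of $(u_2,v_2)$.
\end{enumerate}
\end{prop}

\begin{defn}[the norm of \cite{M,MWP}]
Express $\cD\in\mathfrak B_0$ in the unique gauge in which the first relation in \eqref{gauge} holds. Evolve the resulting $\bar f(v;p^u,l)$ as a free, reflected Vlasov field on exact AdS. With $r$ and $T$ in the integrals referring to this free evolution,
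\begin{equation}\label{norm}
\begin{split}
\|\cD\|={}&\sup_{U\ge0}\int_{\{u=U\}}r\Big(\frac{T_{vv}}{\pv r}+\frac{T_{uv}}{-\pu r}\Big)dv\\
&+\sup_{U\ge0}\int_{\{v=U,\,u\ge0\}}r\Big(\frac{T_{uu}}{-\pu r}+\frac{T_{uv}}{\pv r}\Big)du+\sqrt{-\Lambda}\;\tm_{\cD}|_{\cI}.
\end{split}
\end{equation}
\end{defn}

\section{Statement of the main result}\label{sec:main}

\begin{thmf}
There is an absolute constant $C$ such that, for each integer $n\ge2$, there is a data set $\cD_n\in\mathfrak B_0$ with the following properties.
\begin{enumerate}
\item $\|\cD_n\|\le C/n$.
\item The maximal future development of $\cD_n$ with the reflecting boundary condition contains a point at which $2m/r>1$ and $u<n\pi$.
\end{enumerate}
\end{thmf}

The family $\cD_{1+\lceil1/\varepsilon\rceil}$, $\varepsilon\in(0,1]$, has the properties asserted in Theorem~1 of \cite{M}. The norm is invariant under a change of the unit of length, so the result holds for every $\Lambda<0$. By \eqref{ray}, the outgoing cone of a trapped sphere does not reach $\cI$, so the development contains a black hole region.

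\section{Auxiliary identities for the null geodesic flow}\label{sec:id}

For a null geodesic set
\[
E^-=-\pu r\,p^u,\qquad E^+=\pv r\,p^v,\qquad E=E^++E^-,\qquad\text{so that}\qquad \dot r=E^+-E^- .
\]
The function $E$ is the Kodama energy. Since $\kappa=\bk$ on $\cI$, reflection preserves $E$ and reverses $\dot r$. The first relation in \eqref{geo} gives
\begin{equation}\label{shell}
\dot r^2=E^2-\frac{Al^2}{r^2},\qquad \kappa\dot v=\frac{l^2}{4r^2E^-},\qquad \bk\dot u=\frac{l^2}{4r^2E^+}.
\end{equation}
By \eqref{dm}, \eqref{T} and \eqref{dN},
\begin{equation}\label{mass}
\tm(u,v)=\int E\,d\cN,\quad\text{taken over the particles crossing }\{u\}\times(u,v].
\end{equation}

Given a second null momentum $q$ at the same point, with energy $E_q$ and radial velocity $\dot r_q$, put
\[
X=\tfrac14\Omega^2q^vp^u,\qquad Y=\tfrac14\Omega^2q^up^v .
\]
Where $A>0$ we have $X=E_q^+E^-/A$ and $Y=E_q^-E^+/A$, and therefore
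\begin{equation}\label{XY}
X-Y=\frac{E\dot r_q-E_q\dot r}{2A},\qquad X+Y=\frac{EE_q-\dot r\,\dot r_q}{2A}.
\end{equation}

\begin{lem}\label{L:id}
Along every null geodesic,
\begin{align}
\dot E&=\frac2r\int(X^2-Y^2)\,d\nu(q),\label{Edot}\\
\ddot r&=\frac{l^2}{r^3}\Big(1-\frac{3\tm}r\Big)-\frac2r\int(X-Y)^2\,d\nu(q).\label{rddot}
\end{align}
\end{lem}

\begin{proof}
Differentiate $E^-=(-\Omega^{-2}\pu r)(\Omega^2p^u)$ using \eqref{ray} and \eqref{geo}. The terms containing $\pv\Omega$ cancel. Doing the same for $E^+$, we find
\[
\dot E^-=4\pi rT_{uu}(p^u)^2+Qp^up^v,\qquad \dot E^+=-4\pi rT_{vv}(p^v)^2-Qp^up^v ,
\]
where $Q=2r^{-1}\pu r\,\pv r-\pu\pv r$. By \eqref{wave},
\[
Q=-\frac{\Omega^2}{2r}\Big(1-\frac{3\tm}r\Big)-4\pi rT_{uv}.
\]
Add and subtract the two equations, and use \eqref{T} with $q_up^u=-2X$ and $q_vp^v=-2Y$.
\end{proof}

We continue radial geodesics through the axis and reflect them at $\cI$. We normalise them by $\Omega^2p^u=2$ when ingoing and $\Omega^2p^v=2$ when outgoing. Their energy is then
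\begin{equation}\label{radial}
E=\frac1{2\kappa}\quad\text{(ingoing)},\qquad E=\frac1{2\bk}\quad\text{(outgoing)},
\end{equation}
which is continuous at the axis and at $\cI$. Thus \eqref{Edot} controls $\kappa$ and $\bk$ as well as the particles.

\section{Construction of the initial data}\label{sec:data}

\subsection{The hierarchy of parameters}

Fix $n\ge2$. Three further parameters are chosen in the following order:
\begin{itemize}
\item $a\in(0,1/n]$, small in terms of $n$ (Section \ref{sec:first});
\item $S\ge1$, large in terms of $n$ and $a$ (Section \ref{sec:final});
\item an integer $N$, large in terms of $n$, $a$ and $S$.
\end{itemize}
Let $\sigma_0(x)=x$ and $\sigma_k=-\log(1-\sigma_{k-1})$. Define $x_*>0$ by $\sigma_n(x_*)=S$; that is, $x_*$ is obtained by applying the map $\sigma\mapsto1-e^{-\sigma}$ to $S$ a total of $n$ times. The functions $\sigma_0,\dots,\sigma_n$ are smooth and increasing on $[0,x_*]$, and they vanish at $0$. Put $\beta_0=0$ and $\beta_k=\frac12(\sigma_1+\dots+\sigma_k)$.

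\begin{lem}\label{L:model}
We have $x_*\le2/n$ and, for $1\le k\le n$,
\begin{equation}\label{beta}
\beta_k(x)-\beta_{k-1}(x)=\tfrac12\sigma_k(x)=\frac12\int_0^xe^{2\beta_k}.
\end{equation}
If $k<n$, then $\sigma_k<1$ on $[0,x_*]$, and $\beta_k$ and $\beta_k'$ are bounded in terms of $n$ alone.
\end{lem}

\begin{proof}
Differentiating $\sigma_{k-1}=1-e^{-\sigma_k}$ gives $\sigma_k'=\sigma_{k-1}'e^{\sigma_k}$. Hence $\sigma_k'=e^{2\beta_k}$, which is \eqref{beta}. For $k<n$ we have $\sigma_k=1-e^{-\sigma_{k+1}}<1$, so $\sigma_k'\le e^n$. Finally,
\[
\frac1{\sigma_{k-1}}=\frac12+\frac12\coth\frac{\sigma_k}2\ge\frac12+\frac1{\sigma_k},
\]
and summing over $k$ gives $1/x_*\ge n/2$.
\end{proof}

Let $h=N^{-1/2}$; we may assume that $h\le\min(a,\frac18)$. For $0\le i\le N$ set
\[
d_i=h^{i+1},\qquad w_i=hd_i,\qquad x_i=\frac{i\,x_*}N,\qquad J_i=\Big[-\frac32d_i,-\frac12d_i\Big].
\]
The intervals $J_i$ are pairwise disjoint. The amplitudes are
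\[
a_i=\tfrac18x_*h\quad(i<N),\qquad a_N=a .
\]

\subsection{The initial data family}

Fix a smooth function $\chi(\xi,z,\lambda)\ge0$ with compact support in $(-1,1)\times(1,2)\times(1,2)$ and $8\pi^2\iiint z\lambda\chi=1$. Let $\cD_n\in\mathfrak B_0$ be the data given by Proposition \ref{P:data}, with $\eta=h$, for
\[
F=\sum_{i=0}^NF_i,\qquad F_i(v,z,l)=\frac{a_i}{w_i^2}\,\chi\Big(\frac{v-\frac\pi2+d_i}{w_i},\,z,\,\frac l{w_i}\Big).
\]
\emph{Beam $i$} consists of the particles coming from $F_i$, which are those with $w_i<l<2w_i$. We write $\nu_i$ for its contribution to $\nu$. Let $E_0$ denote the energy of a particle on $\{u=0\}$, and put $M_i=\int_{\text{beam }i}E_0\,d\cN$.

\begin{lem}\label{L:data}
The following hold with absolute implicit constants.
\begin{enumerate}
\item[(i)] On $\{u=0\}$ we have $\tm/r=O(h^2)$ and $2\kappa,\,2\bk=1+O(h)$. Every particle has $\dot r<0$ and $\frac12\le E_0\le3$ there. Moreover $M_i=a_iw_i(1+O(h))$.
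\item[(ii)] $\|\cD_n\|\lesssim1/n$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) We work in the gauge \eqref{gauge}. The final change of coordinate multiplies $\kappa$ by $1+O(h)$ and does not affect the other quantities. Since $\mathcal M[F]\lesssim\sum a_iw_i\lesssim h^2$, we have $2\bk=1+O(h^2)$ and $\arctan r=v/2+O(h^2)$. In particular $r=1+O(h)$ on the support of $F$. With $z=\pv r\,p^u$, the gauge condition gives
\[
\tfrac14\Omega^2p^u=\bk z,\qquad E^-=\frac{A}{1+r^2}\,z,\qquad E^+=\frac{(1+r^2)l^2}{4r^2z}.
\]
As $\pv r>0$, we have $E>0$, so $\tm\ge0$ by \eqref{mass}. Hence $A\le1+r^2$ and $E\le3$, and \eqref{mass} yields $\tm\lesssim\sum a_iw_i\lesssim h^2$. Also $\tm=0$ for $r\le\frac12$. Therefore $A=(1+r^2)(1+O(h^2))$, so $\kappa=\bk(1+O(h^2))$, and both $E$ and $-\dot r$ equal $z(1+O(h^2))$. By \eqref{dN},
\[
M_i=(1+O(h))\,8\pi^2\iiint zF_i\,l\,dz\,dl\,dv=a_iw_i(1+O(h)).
\]

(ii) Consider the free field on AdS. On the support of $F$, both $\pv r$ and $\pv r_{AdS}$ equal $1+O(h)$. Thus the free particles are initially ingoing with $E$ comparable to $1$, and the free beam $i$ has $\int E\,d\cN\lesssim a_iw_i$. On AdS the energy $E$ is conserved. By \eqref{T} and \eqref{dN}, each integral in \eqref{norm} equals
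\[
\frac1{2\pi}\int\frac{E}{r(1+r^2)}\,d\cN ,
\]
taken over the particles crossing the cone in question. Each particle crosses it at most once.

Put $t=\frac{u+v}2$ and $\psi=\frac{v-u}2=\arctan r$. AdS is conformal to the product of $\mathbb R$ and a hemisphere with polar angle $\psi$, and the particles follow reflected great circles:
\[
\cos\psi=\cos\psi_0\,|\cos(t-t_0)|,\qquad \sin\psi_0=l/E .
\]
With $\tau=\operatorname{dist}(t,t_0+\pi\mathbb Z)$ this gives $\max(\psi_0,\tau)\le\psi\le\psi_0+\tau$. At the initial point the particle is ingoing, so we may take $t_0=t+\tau$. Then $0\le v-t_0\le\psi_0$ at that point, and so $t_0=\frac\pi2-d_i+O(w_i)$ for beam $i$.

At all times, $u=t-\psi$ and $v=t+\psi$ lie within $2\psi\le2r$ of $t_0+\pi\mathbb Z$. Hence beam $i$ crosses the cones $u=U$ and $v=U$ at $r\gtrsim w_i$. It crosses them at $r\gtrsim d_i$ unless $U\in\frac\pi2+J_i+\pi\mathbb Z$, which happens for at most one $i$. Consequently
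\[
\|\cD_n\|\lesssim\max_ia_i+\sum_{i=0}^N\frac{a_iw_i}{d_i}+h^2\lesssim a+x_*\lesssim\frac1n.\qedhere
\]
\end{proof}

\section{The first stage of the instability: Beam interactions}\label{sec:first}

\subsection{Notation and the inductive statement}

For $1\le k<n$, the \emph{$k$-th passage} is the strip $(k-1)\pi\le u\le k\pi$. When working in it, we subtract $(k-\frac12)\pi$ from both $u$ and $v$. The strip becomes $-\frac\pi2\le u\le u_+$ with $u_+=\frac\pi2$. The $n$-th passage is defined in the same way, except that it ends at $u_+=-2d_N$.

Cover $[-\frac\pi2,\frac\pi2]$ by the intervals
\[
Z_0=[-\tfrac\pi2,-2d_1],\qquad Z_i=[-2d_i,-2d_{i+1}]\quad(0<i<N),\qquad Z_N=[-2d_N,\tfrac\pi2].
\]
Then $J_i\subset Z_i$, at distance at least $d_i/4$ from the endpoints of $Z_i$. Moreover,
\begin{equation}\label{dist}
\operatorname{dist}(Z_i,J_j)\ge\tfrac14d_j\quad(j<i),\qquad \operatorname{dist}(Z_i,J_j)\ge\tfrac12d_{i+1}\quad(j>i).
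\end{equation}

A \emph{ray of class $i$} is either a particle of beam $i$, or a radial geodesic that leaves the cone $u=-\frac\pi2$ ingoing with $v\in Z_i$. The \emph{gain} of a ray is
\[
G=\log(E/E_0)\quad\text{for a particle},\qquad G=\log E\quad\text{for a radial ray}.
\]
A radial ray of class $i$ has three \emph{legs}. It is first ingoing with $v\in Z_i$, then outgoing with $u\in Z_i$, and then ingoing with $v\in\pi+Z_i$. Every radial null segment in the passage lies on such a leg.

For $0\le k<n$, let $(H_k)$ be the following statement. Here $O_n$ denotes a bound whose constant depends only on $n$.

\begin{quote}
The development contains the strip $0\le u\le k\pi$, and $2\tm/r\le\delta/2$ there. On the cone $u=k\pi$, in the coordinates of passage $k+1$:
\begin{enumerate}
\item[(a)] the particles of beam $i$ have $\dot r<0$ and $v=-d_i+O_n(w_i)$;
\item[(b)] for $i<N$, the rays of class $i$ start with $G=\beta_k(x_i)+O_n(h)$;
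\item[(c)] $|G|\le k+1$ for all particles, and $|\log2\kappa|,\,|\log2\bk|\le k+1$.
\end{enumerate}
\end{quote}

Lemma \ref{L:data} gives $(H_0)$.

\begin{prop}\label{P:pass}
Let $a$ be small in terms of $n$, and let $N$ be large in terms of $n$, $a$ and $S$. Let $1\le k\le n$ and assume $(H_{k-1})$. Then the development contains the $k$-th passage, and the following hold.
\begin{enumerate}
\item[(i)] If $k<n$, then $(H_k)$ holds.
\item[(ii)] If $k=n$, the particles crossing $\{u=-2d_N,\ v\le0\}$ are exactly those of beam $N$. There they satisfy
\[
|v+d_N|<C_nw_N,\qquad \dot r\le-e^{S/2-n-3},
\]
where $C_n\ge1$ depends only on $n$. On this segment $e^{-n-S-1}\le2\kappa\le e^n$, and $r$ is comparable to $v-u$ with constants depending only on $n$ and $S$.
\end{enumerate}
\end{prop}

\subsection{Proof of Proposition \ref{P:pass}}

Throughout the proof, the constants in $\lesssim$, $\approx$ and $O(\cdot)$ depend \emph{only on $n$ if $k<n$}, and only on $n$ and $S$ if $k=n$. By Lemma \ref{L:model}, $\beta_k$ and $\beta_k'$ are $O(1)$ in this sense. Set
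\[
(r_i,\alpha_i)=\begin{cases}(w_i,h),&i<N,\\ (w_N,a),&i=N,\ k<n,\\ (d_N,h),&i=N,\ k=n.\end{cases}
\]
Then $h\le\alpha_i$ and $M_i\lesssim a_iw_i\le\alpha_ir_i$. By the order in which the parameters are chosen, every quantity that is $O(\alpha_i)$ may be assumed small.

Let $K=n+1$ if $k<n$, and $K=n+S+1$ if $k=n$. Suppose that the development contains a strip $-\frac\pi2\le u\le U$, with $U\le u_+$, on which the following bootstrap assumptions hold.
\begin{enumerate}
\item[(B1)] $2\tm/r\le\delta$.
\item[(B2)] $|G|\le K$ on all rays.
\item[(B3)] A particle of beam $i$ has $v\in J_i\cup(\pi+J_i)$ whenever $\dot r\le0$, and $u\in J_i$ whenever $\dot r\ge0$.
\end{enumerate}
Steps 1--4 take place in this strip and improve all three assumptions.

\medskip\noindent\emph{Step 1: The geometry.}
By (B1), (B2), \eqref{mass} and \eqref{radial}, we have $\tm\ge0$, $A\approx1+r^2$ and $\kappa,\bk\approx1$, and $E\approx1$ on all rays. Thus $\pv\arctan r\approx1$. Integrating from the axis and from $\cI$ gives
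\begin{equation}\label{rtan}
r\approx\tan\tfrac{v-u}2 .
\end{equation}
By \eqref{shell}, beam $i$ lies in $\{r\gtrsim w_i\}$, and there is $R=O(1)$ such that its particles satisfy
\begin{equation}\label{fast}
|\dot r|\ge E/2\quad\text{when }r\ge Rw_i .
\end{equation}
If $k=n$, then $u\le-2d_N$, so by (B3) beam $N$ remains ingoing with $v\in J_N$. In all cases, therefore, beam $i$ lies in $\{r\gtrsim r_i\}$.

At a fixed point and for fixed $l$ we have $dq^u/q^u=|d\dot r_q|/E_q$, and $|\dot r_q|\le E_q\approx1$. Since $\bar f\lesssim a_iw_i^{-2}$ on beam $i$, it follows that
\begin{equation}\label{density}
\int d\nu_i\lesssim a_i .
\end{equation}
In \eqref{mass}, beam $j$ contributes $O(M_j)$, and it contributes only if $r_j\lesssim r$. Summing the geometric series over $j<N$, we obtain
\begin{equation}\label{mr}
\frac{\tm}r\lesssim h+\min\Big(\alpha_N,\frac{w_N}r\Big).
\end{equation}
Hence $2\tm/r\le\delta/2$, which improves (B1). Also $A=1+r^2+O(h)$ wherever $r\gtrsim d_N$.

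\medskip\noindent\emph{Step 2: The paths of the particles.}
Consider a particle of beam $i$ in the region $r\le Rw_i$. For $i=N$ this can occur only if $k<n$, so $a_i\le\alpha_i$. By (B3) and \eqref{rtan}, one of $u,v$ lies in $J_i$ and $v-u=O(hd_i)$. Hence both lie in $Z_i$, and by (B3) no other beam is present at that point. Since $X,Y\lesssim1$, equations \eqref{rddot} and \eqref{density} give
\[
\ddot r\ge\frac1r\Big(\frac1{2R^2}-O(\alpha_i)\Big)\gtrsim\frac1{w_i}.
\]
As $|\dot r|\lesssim1$, the particle stays in this region for an affine time $O(w_i)$, and it turns there once.

Outside this region, \eqref{fast} shows that $\dot r$ changes sign only at $\cI$. After a reflection we have $v\in\pi+J_i$ and $u\le\frac\pi2$, so $r\gtrsim1$. Thus a particle also has at most three legs: ingoing, outgoing, ingoing. Using \eqref{fast} to replace $ds$ by $dr$, we find that along the whole path
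\begin{equation}\label{ints}
\int r^{-2}ds\lesssim r_i^{-1},\qquad \int r^{-3}ds\lesssim r_i^{-2}.
\end{equation}

On an ingoing leg $E^-\ge E/2$, so $\dot v\lesssim w_i^2/r^2$ by \eqref{shell}. Likewise $\dot u\lesssim w_i^2/r^2$ on the outgoing leg. Therefore
\begin{equation}\label{drift}
v\text{ varies by }O(w_i^2/r_i)\text{ on legs 1 and 3, and so does }u\text{ on leg 2.}
\end{equation}
We have $v-u=O(w_i)$ at the turning point and $v=u+\pi$ at $\cI$. Starting from $(H_{k-1})$(a), we conclude that on the three legs, respectively,
\begin{equation}\label{pos}
v=-d_i+O(w_i),\qquad u=-d_i+O(w_i),\qquad v=\pi-d_i+O(w_i).
\end{equation}
Since $w_i=hd_i$, this improves (B3).

\medskip\noindent\emph{Step 3: The exchange of energy.}
Fix a ray of class $i$. By \eqref{Edot},
\[
\dot G=\sum_{j=0}^NI_j,\qquad I_j=\frac2{rE}\int(X-Y)(X+Y)\,d\nu_j .
\]
Let $\mu_j(u,v)=\int E_0\,d\cN$, taken over the particles of beam $j$ that cross $\{u\}\times(u,v]$. Then $0\le\mu_j\le M_j$. Since $E_0$ is constant along each particle, \eqref{dN} shows that along our ray
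\begin{equation}\label{mu}
\dot\mu_j=-\int(X-Y)\,E_0(q)\,d\nu_j .
\end{equation}
Suppose that, along one leg, $X-Y$ has the same sign for all $q$ in beam $j$. Then $\mu_j$ is monotone on that leg. Since $X+Y\lesssim1$, we get
\begin{equation}\label{flux}
\int_{\text{leg}}|I_j|\,ds\lesssim\frac{M_j}{\inf r},
\end{equation}
where the infimum is over the points at which the leg meets beam $j$.

The sign condition holds for a radial ray, because $X$ or $Y$ vanishes identically on each leg. It also holds whenever $j\ne i$. Indeed, $Z_i\cap J_j=\emptyset$, so by (B3) the ray meets only particles of beam $j$ that move in the opposite direction, and \eqref{XY} applies. We now distinguish three contributions.

\smallskip\noindent\emph{(a) The beam $j=i$.} We claim that $\int|I_i|\,ds\lesssim\alpha_i$. For a radial ray this follows from \eqref{flux}. Let the ray be a particle, and let $q$ belong to the same beam.

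If the two move in the same direction, then $X,Y\lesssim w_i^2/r^2$ by \eqref{shell}. If they move in opposite directions, then $r\lesssim w_i$ or $r\gtrsim1/w_i$ by \eqref{pos} and \eqref{rtan}, and $X,Y\lesssim(1+r^2)^{-1}$. In either case $X,Y\lesssim w_i/r$. Hence $|I_i|\lesssim a_iw_i^2r^{-3}$ by \eqref{density}, and the claim follows from \eqref{ints}.

\smallskip\noindent\emph{(b) The beams $j\ne i$, on legs 2 and 3.} At a meeting point on leg 2 we have $u\in Z_i$ and $v\in J_j\cup(\pi+J_j)$. If $v\in J_j$, then $j>i$, and $r\gtrsim d_{i+1}$ by \eqref{dist}. Otherwise $r\gtrsim1$. At a meeting point on leg 3 we have $v\in\pi+Z_i$ and $u\in J_j$, so again $r\gtrsim1$. By \eqref{flux}, the total contribution is
\[
\lesssim\sum_{j>i}\frac{w_j}{d_{i+1}}+\sum_jw_j\lesssim h .
\]

\smallskip\noindent\emph{(c) The beams $j\neq i$, on leg 1.} This is the main term. At a meeting point, $v\in Z_i$ and $u=-d_j+O(w_j)$. Hence $j<i$ and $r\gtrsim d_j$. For $j<N$ define
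\[
e_j=\sup\big\{|G-\beta_k(x_j)|:\ \text{points with }-2d_j\le u\le U\text{ on rays of class }j\big\},
\]
with $e_j=0$ if there are no such points. By (B2), $e_j\lesssim1$.

Both the ray and the particle $q$ that it meets have $l\le2w_j$, so $Al^2/r^2\lesssim h^2$ for both. By \eqref{shell} and \eqref{XY}, $X+Y=A^{-1}EE_q(1+O(h^2))$. Moreover $E_q=E_0(q)\,e^{\beta_k(x_j)+O(e_j)}$. Comparing with \eqref{mu}, we obtain
\begin{equation}\label{main}
I_j=\frac2{rA}\,e^{\beta_k(x_j)+O(h+e_j)}\,(-\dot\mu_j),\qquad -\dot\mu_j\ge0 .
\end{equation}

To compute $rA$, we integrate $\pv r=\kappa A$ along the outgoing cone through the meeting point $(u,v)$. For $u\le v'\le-2d_{j+1}$, the point $(u,v')$ lies on a radial ray of class $j$, and $u\ge-2d_j$. Hence $2\kappa(u,v')=e^{-\beta_k(x_j)+O(e_j)}$ by \eqref{radial}. By Step 1, $A=1+O(h)$ on this interval, apart from an initial piece of length $d_{j+1}=hd_j$ on which $A\approx1$. Therefore
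\[
r(u,-2d_{j+1})=\tfrac12d_j\,e^{-\beta_k(x_j)+O(h+e_j)} .
\]
At the meeting point we have $v\ge-2d_{j+1}$ and $A\ge1-O(h)$, so
\begin{equation}\label{rA}
rA\ge\tfrac12d_j\,e^{-\beta_k(x_j)+O(h+e_j)} .
\end{equation}
Call the ray \emph{tracked} if $i<N$, or if it is a particle of beam $N$. On leg 1 of a tracked ray we have $v\le0$. Then $r(u,v)-r(u,-2d_{j+1})=O(hd_j)$ and $A=1+O(h)$, so \eqref{rA} holds with equality.

At the start of leg 1, all of beam $j$ lies inside the ray, so $\mu_j=M_j$. When the ray reaches $u=-2d_i$ it is still on leg 1, while all of beam $j$ is on leg 3, with $v\in\pi+J_j$. At that point $\mu_j=0$. Finally, Lemma \ref{L:data} gives $4M_j/d_j=\frac{x_*}{2N}(1+O(h))$. Integrating \eqref{main} along leg 1 up to any point, we conclude that
\[
\int I_j\,ds=\theta_j\,\frac{x_*}{2N}\,e^{2\beta_k(x_j)}+O\Big(\frac{h+e_j}N\Big)
\]
for some $\theta_j\in[0,1]$. We may take $\theta_j=1$ if the ray is tracked and the endpoint has $u\ge-2d_i$.

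\medskip\noindent\emph{Step 4: The gain.}
Let $G_{\rm in}$ be the gain of the ray at its start. Adding (a), (b) and (c), we find that at every point of a ray of class $i$,
\begin{equation}\label{sum}
G-G_{\rm in}=\frac{x_*}{2N}\sum_{j<i}\theta_j\,e^{2\beta_k(x_j)}+O\Big(\alpha_i+\frac1N\sum_{j<i}e_j\Big).
\end{equation}
When all $\theta_j=1$, the first term on the right is a Riemann sum for the integral in \eqref{beta}. It then equals $\beta_k(x_i)-\beta_{k-1}(x_i)+O(1/N)$. For $i<N$ we have $G_{\rm in}=\beta_{k-1}(x_i)+O(h)$ by $(H_{k-1})$(b). Hence
\[
e_i\lesssim h+\frac1N\sum_{j<i}e_j\qquad(i<N),
\]
and the discrete Gr\"onwall inequality gives
\begin{equation}\label{e}
e_i\lesssim h\qquad(i<N).
\end{equation}
The error in \eqref{sum} is therefore $O(\alpha_i)$. On every ray we obtain
\begin{equation}\label{Gbound}
-\tfrac12\le G-G_{\rm in}\le\tfrac12\sigma_k(x_*)+\tfrac12 .
\end{equation}
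Recall that $|G_{\rm in}|\le k$. If $k<n$, then $\sigma_k(x_*)<1$, so $|G|\le k+1\le K-1$. If $k=n$, then $|G|\le n+\frac12(S+1)\le K-1$. This improves (B2).

\medskip\noindent\emph{Step 5: Conclusion.}
By $(H_{k-1})$, the assumptions (B1)--(B3) hold with room to spare on $u=-\frac\pi2$. The functions $\tm/r$, $\kappa$ and $\bk$ are continuous up to the axis and $\cI$, and the particles form a compact family moving continuously with $u$. If the improved bounds hold for $u<U$, then Proposition \ref{P:ext}(i) extends the solution beyond $u=U$, and (B1)--(B3) hold on a slightly larger strip. Starting from Proposition \ref{P:max}, we conclude by continuity that we may take $U=u_+$.

Let $k<n$. On $u=\frac\pi2$ all particles are on leg 3. Parts (a), (b) and (c) of $(H_k)$ follow from \eqref{pos}, \eqref{e} and the bound $|G|\le k+1$, respectively.

Let $k=n$. On $u=-2d_N$ the beams $j<N$ are on leg 3, with $v\in\pi+J_j$, while beam $N$ is on leg 1. By \eqref{drift}, the coordinate $v$ of a particle of beam $N$ has changed by $O(hw_N)$ during this passage. For large $N$ this is at most $w_N$. Together with $(H_{n-1})$(a), this gives a constant $C_n$ that does not depend on $S$.

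For these particles all $\theta_j$ in \eqref{sum} equal $1$, so
\[
G=G_{\rm in}+\tfrac12S+O(h)\ge\tfrac12S-n-1 .
\]
Since $E_0\ge\frac12$, the bound on $\dot r$ follows from \eqref{fast}. The upper bound on $\kappa$ follows from \eqref{kmono} and $(H_{n-1})$(c), the lower bound from (B2), and the statement about $r$ from \eqref{rtan}. \qed

\section{The final stage of the instability: Formation of a black hole region}\label{sec:final}

\subsection{A criterion for trapped surface formation}

\begin{prop}\label{P:trap}
Let $u_*<v_-<v_+$ and $P,W>0$. Suppose that the segment $\Sigma=\{u_*\}\times(u_*,v_+]$ lies in the maximal development, and put $V(v)=\int_{v_-}^v\kappa(u_*,v')\,dv'$. Assume that:
\begin{enumerate}
\item $V(v_+)=2W$, $r(u_*,v_-)>W$, and $r\le1$ on $\Sigma$;
\item every particle crossing $\Sigma$ has $0<V<W$, $\dot r\le-2P$ and $0<l\le PW$ there;
\item the number $\cN_0$ of these particles exceeds $5W/P$.
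\end{enumerate}
Then the development contains a trapped sphere with $u<v_-$.
\end{prop}

\begin{proof}
Suppose instead that $A\ge0$ at all points of the development with $u<v_-$. At those points $\pv r\ge0$, $E^\pm\ge0$ and $\tm\ge0$.

\smallskip\noindent\emph{Existence of the solution.} No particle crosses $\{u_*\}\times(u_*,v_-]$. The triangle $\{u_*\le u\le v\le v_-\}$ is therefore vacuum. It is a piece of AdS, with
\[
\arctan r(u,v)=\int_u^v\kappa(u_*,v')\,dv',
\]
and so it belongs to the maximal development. Choose $u_1<v_-$ with $r(u_1,v_-)=W$, and let $\mathcal R=[u_*,u_1]\times[v_-,v_+]$.

On the part of $\mathcal R$ in the development, the monotonicity of $r$ gives $W\le r\le1$, and $A\ge0$ gives $\tm\le1$. By Proposition \ref{P:ext}(ii), there can be no first point of $\mathcal R$ outside the development. Hence the development contains $\mathcal R$. All particles in $\mathcal R$ come from $\Sigma$.

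\smallskip\noindent\emph{The particles keep falling.} By \eqref{rddot} we have $\ddot r\le l^2/r^3$. So $\dot r^2+l^2/r^2$ is nondecreasing as long as $\dot r<0$. This gives $\dot r^2\ge4P^2-l^2/W^2\ge3P^2$ in $\mathcal R$. Thus every particle in $\mathcal R$ satisfies
\begin{equation}\label{fall}
E\ge E^-\ge-\dot r\ge P .
\end{equation}

\smallskip\noindent\emph{The beam stays thin.} Let $\Phi=V(v)-W^2/r$. We claim that $\Phi<W$ on all particles in $\mathcal R$. This is true on $\Sigma$. If the claim fails, choose a point $(u',v')$, with $u'$ least, at which a particle has $\Phi=W$. Then $\dot\Phi\ge0$ for this particle at this point.

Since $\pu r<0$, we have $\Phi(u,v')>W$ for $u_*\le u<u'$, so these points are vacuum. By \eqref{kmono}, $\kappa(u',v')=V'(v')$. Now \eqref{shell} and \eqref{fall} give
\[
\dot\Phi=\kappa\dot v+\frac{W^2}{r^2}\,\dot r\le\frac1{r^2}\Big(\frac{l^2}{4P}-PW^2\Big)<0,
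\]
a contradiction. This proves the claim.

\smallskip\noindent\emph{The trapped sphere.} The claim gives $V<W+W^2/r\le2W$ on all particles in $\mathcal R$, so none of them reaches $v=v_+$. They all leave $\mathcal R$ through $u=u_1$. By \eqref{mass} and \eqref{fall},
\[
\tm(u_1,v_+)\ge P\cN_0>5W .
\]
On the other hand, $A\le2$ and \eqref{kmono} give
\[
r(u_1,v_+)=W+\int_{v_-}^{v_+}(\kappa A)(u_1,v)\,dv\le W+2V(v_+)=5W .
\]
Hence $A\le2-2\tm/r<0$ at $(u_1,v_+)$, contrary to our assumption.
\end{proof}

\subsection{Completion of the proof of Theorem 1}

Fix $a$ as required by Proposition \ref{P:pass}, and let $C_n$ be the constant in part (ii) of that proposition. Choose $S$ so large that
\[
P:=\tfrac12e^{S/2-n-3}>20\,C_ne^n/a ,
\]
and then take $N$ large. By Lemma \ref{L:data}(ii), $\|\cD_n\|\le C/n$. By induction on $k$, starting from $(H_0)$, the conclusion of Proposition \ref{P:pass}(ii) holds.

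In the coordinates of the $n$-th passage, set
\[
u_*=-2d_N,\qquad v_-=-d_N-C_nw_N,\qquad W=C_ne^nw_N .
\]
We check the three hypotheses of Proposition \ref{P:trap}.
\begin{enumerate}
\item By the lower bound on $\kappa$, the equation $V(v_+)=2W$ has a solution $v_+=v_-+O(w_N)$, with a constant depending on $n$ and $S$. Since $w_N=hd_N$, for large $N$ we have $v_+<0$, and $r(u_*,v_\pm)$ is comparable to $d_N$. Hence $W<r(u_*,v_-)$, and $r\le1$ on $\Sigma$.
\item Beam $N$ lies in $v_-<v<v_-+2C_nw_N$, where $0<V<W$ because $2\kappa\le e^n$. Its particles have $\dot r\le-2P$ and $l\le2w_N\le PW$. No other beam meets $\Sigma$.
\item Since $E_0\le3$, we have $\cN_0\ge M_N/3\ge aw_N/4>5W/P$.
\end{enumerate}
The development therefore contains a trapped sphere with $u<v_-<0$. In the original coordinates this sphere has $u<(n-\frac12)\pi$. The proof of Theorem 1 is complete. \qed

\end{document}
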